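# Tacit Collusion with Hidden Bids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bidders meet in a first-price auction in every period. Their values are private, independent, and continuously distributed. The seller announces only who has won, and the bidders can neither talk nor pay one another. Equilibria in public strategies are known to fall short of full collusion in this setting. We prove a folk theorem in pure private strategies: with three or more patient bidders, every interior feasible and individually rational payoff vector is a sequential equilibrium payoff. The same holds for two bidders who observe a public coin. In particular, the allocation can be almost efficient while the seller earns almost nothing. The construction interleaves the bidders' bids and occasionally audits a past winner, using the fact that a losing bid is a lower bound on the winning one.

## 1 Introduction

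A bidding ring has two tasks. It must keep the price low, and it must steer each object to the member who values it most. Taking turns accomplishes the first task. The second requires the members to act on private information that each of them would like to exaggerate.

Repeated sales of timber, procurement contracts, and advertising slots all give a ring the means to discipline exaggeration, since a member who claims a high value today can be made to yield tomorrow. Two policies aim to take these means away. Competition law forbids communication, and a seller can keep the bids secret. If only the winner is announced, the public record does not show how strong a claim she made. Skrzypacz and Hopenhayn (2004) show that a ring whose members condition on this record alone cannot extract the full surplus.

Do the two policies still restrain the ring when bidders also remember their own bids? We study this question in the standard model of independent private values, with a continuum of values and a continuum of bids. The continuum creates two obstacles. A bidder can send a signal only by winning or losing an object whose value she privately knows, so she cannot be kept indifferent among her signals. Moreover, when bids are spread smoothly, a small lie about a past bid is almost impossible to detect.

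Section 3 states the main result. Theorem 1 identifies the limit set of equilibrium payoffs as the entire feasible and individually rational set. Bidders may be asymmetric, and the strategies are pure. Corollary 1 concludes that patient bidders can approach first-best collusion. With three or more bidders, no public randomization is used. With two bidders, our proof needs a public coin.

Section 4 constructs the bids. Each bidder concentrates her bids on finitely many small numbers, and the numbers of different bidders alternate. Proposition 1 shows that this pattern is an exact and almost efficient equilibrium of a one-shot auction with almost balanced transfers. The transfers depend on a coarse description of the winning bid.

Section 5 shows how the bidders elicit that description. A few past winners are chosen at random and asked to describe their bids through the timing of a later win. If a winner understates her bid, a rival's losing bid contradicts her with probability bounded away from zero. The rival has no evidence to show, but Proposition 2 supplies a continuation game in which he accuses her exactly when he knows that she has lied. Section 6 discusses the assumptions.

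### 1.1 Related Literature

First, this paper belongs to the literature on collusion in auctions, which builds on McAfee and McMillan (1992). When bidders can communicate and have finitely many types, future play can replace side payments (Fudenberg, Levine and Maskin, 1994; Athey and Bagwell, 2001; Aoyagi, 2007). With a continuum of values, Aoyagi (2003) and Vergote (2011) improve on bid rotation without reaching efficiency. Skrzypacz and Hopenhayn (2004) and Blume and Heidhues (2006) improve on it without communication, and they approach efficiency as the ring becomes large. We keep the number of bidders fixed.

The closest result is that of Hörner and Jamison (2007). They approximate first-best profits with private strategies in a repeated Bertrand game where a firm learns only whether it has sold. The idea that private strategies can overcome minimal feedback, with sales serving as messages, is theirs. To our knowledge, their theorem is for finitely many cost levels. Rachmilevitch (2014) obtains an approximate first best with two bidders and three values. We treat continuous distributions and characterize the whole limit payoff set. Our bidders observe more than those of Hörner and Jamison, so our theorem does not contain theirs.

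Second, the proof draws on the theory of repeated games. The passage from transfers to continuation payoffs follows Abreu, Pearce and Stacchetti (1990) and Fudenberg, Levine and Maskin (1994). Delayed reports appear in Compte (1998) and Kandori and Matsushima (1998), and accusations and random checks in Ben-Porath and Kahneman (1996, 2003). Those papers have costless messages. The conflict between indifference and private payoff shocks is studied by Bhaskar, Mailath and Morris (2008). Our one-shot transfers adapt the knockout mechanisms of Mailath and Zemsky (1991) and McAfee and McMillan (1992), and our interleaved levels resemble the priority games of Blumrosen, Nisan and Segal (2007).

## 2 Model

There are $N\ge2$ bidders and one object for sale in each period $t=0,1,\dots$. Bidder $i$'s value has a distribution function $F_i$ that is continuous and strictly increasing on $[0,1]$, with $F_i(0)=0$ and $F_i(1)=1$. Values are independent across bidders and periods. A period has three stages:

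- **(Value stage)** Each bidder privately learns her current value.
- **(Auction stage)** Each bidder abstains or submits a bid in $[0,\infty)$. The highest bidder wins and pays her bid. Ties are broken uniformly, and the object is unsold if all abstain.
- **(Announcement stage)** The seller announces who has won, or that the object is unsold.

The winner's payoff is her value minus her bid, and the others receive zero. Writing $g_{it}$ for her payoff in period $t$, bidder $i$ maximizes the expectation of $(1-\delta)\sum_t\delta^t g_{it}$, where $\delta\in(0,1)$. There are no messages and no side payments. The bidders *have a public coin* if an independent fair coin is publicly tossed at the end of every period.

### 2.1 Strategies and Solution Concept

The public history lists past announcements and coin tosses, if any. A bidder's private history adds her own past values and bids. A pure strategy is a measurable map from her private history and current value to a bid or abstention.

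We derive beliefs from trembles, as in Kreps and Wilson (1982). Fix a distribution with an atom at abstention and full support on $[0,\infty)$. Independently across bidders and periods, replace a prescribed bid by a draw from this distribution with probability $\kappa$, and a prescribed abstention with probability $\kappa^2$.

Every announcement compatible with a bidder's own action then has positive probability, so Bayes' rule determines her belief at every feasible private history. Before normalization, this belief is a polynomial in $\kappa$ whose coefficients are finite signed measures. The normalized belief therefore converges in total variation as $\kappa\to0$.

A profile is a *sequential equilibrium* if, under these limit beliefs, each bidder's strategy is optimal at the start of every period after every feasible private history. As usual with continuous types, this requires an optimal bid for almost every current value.

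## 3 Hidden Bids Do Not Restrain Patient Bidders

An allocation rule is a measurable map $q:[0,1]^N\to[0,1]^N$ with $\sum_iq_i\le1$. Let

$$V=\Big\{\big(\mathbf E[v_iq_i(v)]\big)_{i=1}^N:\ q\text{ is an allocation rule}\Big\}.$$

These are the payoffs that a ring could achieve if it knew all values and obtained the objects for free. The set $V$ is convex and has nonempty interior. Its support function is

$$h(\lambda)=\max_{w\in V}\lambda\cdot w=\mathbf E\big[\max\{0,\lambda_1v_1,\dots,\lambda_Nv_N\}\big].$$

**Theorem 1 (Folk theorem).**

*(a) For every $\delta$, every sequential equilibrium payoff vector belongs to $V$.*

*(b) Suppose that $N\ge3$, or that $N=2$ and the bidders have a public coin. Every interior point of $V$ is the payoff vector of a pure sequential equilibrium for all $\delta$ sufficiently close to one.*

*Proof.* See Appendix A.1.

**Corollary 1 (First-best collusion).** *Under the hypothesis of Theorem 1(b), fix $\gamma>0$. For all $\delta$ sufficiently close to one, some pure sequential equilibrium gives the bidders a total payoff above $\mathbf E[\max_iv_i]-\gamma$ and gives the seller an average discounted revenue below $\gamma$.*

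*Proof.* See Appendix A.2.

With three bidders and uniform values, for example, competition gives the bidders $1/4$ in total and bid rotation gives them $1/2$. Corollary 1 brings them arbitrarily close to $3/4$.

The reason is that an announcement means more to a participant than to an outsider. A bidder who lost with a high bid knows that the winner's bid was high too. The next two sections turn this knowledge into a price for bidding high.

## 4 Bid Ladders

Fix a unit vector $\lambda\in\mathbb R^N$ of welfare weights. Call bidder $i$ *active* if $\lambda_i>0$, and suppose that $n\ge2$ bidders are active. This section studies a one-shot auction among them, in which transfers are available and can depend on the winning bid.

**Definition 1.** A *ladder* has levels $k=1,\dots,K$. Level $k$ has an active *owner* $o(k)$ and a *pooling bid* $a_k$. Every active bidder owns a level, consecutive levels have different owners, and

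$$0=a_1<\dots<a_K<a_{K+1}:=\infty.$$

The *level of a bid* $b$ by bidder $i$ is the lowest $k$ with $o(k)=i$ and $b<a_{k+1}$. If there is no such $k$, the level is $\infty$.

A *ladder auction* adds transfers to the first-price auction. Suppose that $i$ wins with a bid of level $k$. Every active bidder $j$, including $i$, pays a fee $\varepsilon/\lambda_j$, where $\varepsilon>0$. In addition, for each active $j\ne i$, the winner pays $s_{jk}/\lambda_i$ and bidder $j$ receives $r_{jk}/\lambda_j$.

**Proposition 1.** *For every $\gamma>0$, there is a ladder auction with a pure Bayesian equilibrium in bounded bids that has the following properties.*

*(a) The $\lambda$-weighted sum of expected payoffs, including transfers, is at least $h(\lambda)-\gamma$.*

*(b) The transfers satisfy $r_{jk}\le s_{jk}+\gamma$.*

*(c) For active $i\ne j$, the payment $s_{jk}$ strictly increases as $k$ runs through $i$'s levels and then $\infty$.*

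*(d) Each active bidder abstains with positive probability, and $o(k)$ bids exactly $a_k$ with positive probability. For $k<K$ and any $b\in[a_k,a_{k+1})$, bidder $o(k)$ bids in $(b,a_{k+1})$ with positive probability.*

*Proof.* See Appendix A.3.

The transfers approximate a knockout auction. Suppose that two bidders have uniform values and that a winner who reports $u$ pays $u/3$ to the loser. A bidder with value $v$ who reports $u$ earns $uv-u^2/2+1/6$, so she reports truthfully. The ladder is a coarse version of such a scheme, with very small bids serving as the reports.

Pooling alone would not be an equilibrium, because a bidder at $a_k$ could shade her bid without losing more often. We therefore fill each gap $(a_k,a_{k+1})$ with a small mass of bids from the two adjacent owners. The atoms remain, and they make lies detectable. A winner who understates her level as $k$ asserts that her bid was below $a_{k+1}$, where a rival has an atom.

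## 5 Audits Without Evidence

Fix a closed ball $W$ of radius $\rho$ such that the concentric ball of radius $2\rho$ lies in $V$. Then

$$\lambda\cdot w\le h(\lambda)-\rho\qquad\text{for all }w\in W\text{ and all unit vectors }\lambda.\tag{1}$$

A *round* consists of $\ell$ periods of the auction, numbered $0,\dots,\ell-1$, and a transfer vector $X$ that depends only on their public history. Bidder $i$'s payoff in the round is $\sum_{t<\ell}\delta^tg_{it}+X_i$. In the repeated game, $X$ will be delivered through continuation play.

**Definition 2.** A unit vector $\lambda$ is *enforceable* if there are $\ell$, $M$, and $\xi>0$ with the following property. For all $\delta$ close to one, some round of length $\ell$ with $\|X\|\le M$ has a pure sequential equilibrium, with bids at most $M$ and expected payoff vector $z$, such that

$$\lambda\cdot(\ell w+X-z)\le-\xi\qquad\text{for every }w\in W\text{ and every public history.}\tag{2}$$

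**Proposition 2.** *Under the hypothesis of Theorem 1(b), every unit vector is enforceable.*

*Proof.* See Appendix A.4.

The main case has $n\ge2$ active bidders. Take a ladder auction from Proposition 1, a power of two $T$, and fines $P$ and $D$. In each period, the rules below say who is *entitled* to win. Everyone else abstains. All charges, credits, and fines are entries of $X$.

- **(Bidding stage)** In periods $0,\dots,T-1$, the active bidders are entitled and play the equilibrium of Proposition 1. If one of them wins in period $t$, each active $j$ is charged $\delta^t\varepsilon/\lambda_j$.

- **(Selection stage)** For each ordered pair $(i,j)$ of distinct active bidders, $\log_2T$ periods generate the binary digits of a date $\tau_{ij}\in\{0,\dots,T-1\}$. One bidder outside $\{i,j\}$ is entitled. She bids $0$ if her value exceeds her median and abstains otherwise. If she wins in period $t$, the digit is $1$ and she is charged $\delta^t$ times her median. Otherwise the digit is $0$. When $N=2$, nobody is entitled and the coin supplies the digits.

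- **(Audit stage)** A date $\tau$ is audited if an active bidder $i$ won at $\tau$ and the set $J=\{j:\tau_{ij}=\tau\}$ is nonempty. The audits take place one after another and last $K+2$ periods each. Idle periods bring the length of this stage to $n(n-1)(K+2)$.

In the audit of date $\tau$, we call its winner $i$ the *claimant*. The audit has three parts.

1. **Claim.** In the $k$th period, for $k\le K$, the claimant is entitled if she owns level $k$ and has not yet claimed. She then bids $0$ if her bid at $\tau$ was below $a_{k+1}$, and abstains otherwise. By winning she *claims* level $k$, and she is charged $\delta^t\mathbf E[v_i]$, where $t$ is the current period of the round. If she never claims, her claim is $\infty$. Given the claim $k$, the *stakes* are applied: for each $j\in J$, she is charged $T\delta^\tau s_{jk}/\lambda_i$ and $j$ is credited $T\delta^\tau r_{jk}/\lambda_j$.

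2. **Challenge.** After a claim $k<K$, the *witness* $o(k+1)$ is entitled in period $K+1$ of the audit. The claimant is *guilty* if her bid at $\tau$ was at least $a_{k+1}$. The witness is *justified* if his bid at $\tau$ was at least $a_{k+1}$. He bids $0$ if he is justified and abstains otherwise. By winning he *challenges* the claim.

3. **Trial.** After a challenge, both are entitled in the last period of the audit. The claimant bids $0$ if she is guilty and abstains otherwise. The witness abstains if he is justified and bids $0$ otherwise. Whichever of them wins is fined $P$. If the object is unsold, both are fined $2P$.

Finally, a bidder who wins without being entitled commits a *trespass*. She is fined $D$, and the lowest-numbered active bidder $j$ other than her is fined $D/\lambda_j$. A trespass during an audit makes that audit *void*: nobody is entitled in its remaining periods, and its transfers other than trespass fines are cancelled.

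The trial is a game of chicken in which someone must accept a fine. It has one equilibrium in which the claimant does so and another in which the witness does. Their private memories select between the two. A justified witness knows that the claimant is guilty, and a guilty claimant infers from the challenge that the witness is justified. An innocent claimant knows that a challenge is baseless, and an unjustified witness believes her claim. The fine therefore falls on the party who deviated, although no third party could tell which one that was.

## 6 Discussions

### 6.1 Two Bidders

The audit stakes are of order $T$, and both parties to a transfer know something about which dates would favor them. We therefore split the winner's payment into bilateral parts and let an outsider to each part choose its date. With two bidders there is no outsider. This is the only use of the coin, and we do not know whether Theorem 1(b) holds for $N=2$ without it.

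### 6.2 What the Seller Discloses

The proof uses the option to abstain and the public announcement of the winner, including the announcement that there was no sale. It does not cover a seller who tells each bidder only whether she herself has won. The theorem also concerns the limit of patient bidders, so hiding bids may still hinder collusion at a fixed discount factor.

## 7 Concluding Remarks

When the winner is announced, hiding bids and prohibiting communication leave the limit payoffs of a patient ring of three or more bidders unrestricted. The bound for public strategies disappears once bidders use their own past bids, even with continuously distributed values. The argument does not ask anyone to be indifferent about a report. Natural next steps are to allow correlated values and to determine how fast the ring's loss vanishes as $\delta\to1$.

## Appendix A: Proofs

Throughout, it suffices to rule out one-period deviations. Limit beliefs obey Bayes' rule across every period whose outcome has positive probability given the bidder's belief and action. Backward induction then rules out deviations of finite length. Stage payoffs are bounded above and prescribed bids are bounded, so discounting rules out infinite deviations.

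### A.1 Proof of Theorem 1

**Part (a).** Let $q_i^t(v)$ be the probability that $i$ wins in period $t$ when that period's value profile is $v$. Then $q=(1-\delta)\sum_t\delta^tq^t$ is an allocation rule. Bidder $i$'s equilibrium payoff is at most $\mathbf E[v_iq_i(v)]$, and it is at least zero because she can always abstain. Scaling down each $q_i$ shows that the payoff vector lies in $V$.

**Part (b).** Let $w^0$ be an interior point of $V$, and take the ball $W$ of Section 5 to be centered at $w^0$. By Proposition 2, every unit vector $\lambda$ has a round satisfying (2). The vectors $\ell w+X-z$ are bounded uniformly in $\delta$, so the same round satisfies (2), with $\xi/2$ in place of $\xi$, on a neighborhood of $\lambda$. By compactness, finitely many rounds and a single $\xi>0$ serve all unit vectors.

Write any $w\in W$ as $w^0+r\lambda$, with $\|\lambda\|=1$ and $0\le r\le\rho$. In state $w$, the bidders play a round that serves $\lambda$ and then move to the state

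$$w'=\delta^{-\ell}\big(w+(1-\delta)(X-z)\big).\tag{3}$$

Uniformly over states and histories,

$$w'-w=(1-\delta)(\ell w+X-z)+O\big((1-\delta)^2\big).$$

If $r\le\rho/2$, this gives $w'\in W$ for $\delta$ close to one. If $r>\rho/2$, then (2) gives

$$\|w'-w^0\|^2\le r^2-\rho\xi(1-\delta)+O\big((1-\delta)^2\big),$$

and again $w'\in W$. Starting from $w^0$, this defines a pure profile whose state depends only on the public history.

By (3),

$$(1-\delta)\sum_{t<\ell}\delta^tg_{it}+\delta^\ell w_i'=w_i+(1-\delta)\Big(\sum_{t<\ell}\delta^tg_{it}+X_i-z_i\Big).\tag{4}$$

Taking expectations and iterating shows that the continuation payoff in state $w$ is $w$, whatever happened in earlier rounds.

Play in a round depends on earlier rounds only through the public state, and values and trembles are independent over time. Beliefs about the current round are thus the same as when that round is played in isolation. By (4), a one-period deviation is profitable in the repeated game only if it is profitable in the round. The profile is therefore a sequential equilibrium with payoff $w^0$. ∎

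### A.2 Proof of Corollary 1

The efficient allocation rule gives a point of $V$ whose coordinates sum to $\mathbf E[\max_iv_i]$. This point is a limit of interior points, to which Theorem 1(b) applies. The bound on revenue follows because revenue and the bidders' payoffs sum to at most $\mathbf E[\max_iv_i]$. ∎

### A.3 Proof of Proposition 1

Label the active bidders $1,\dots,n$ so that $\lambda_1\le\dots\le\lambda_n$. We multiply bidder $i$'s payoff by $\lambda_i$ and call $u=\lambda_iv_i$ her *type*. Its quantile function $\varphi_i=\lambda_iF_i^{-1}$ is continuous and strictly increasing. Choose

$$0<\varepsilon<\min\Big\{\lambda_1,\frac{\gamma}{n+2}\Big\},\qquad H_0=\prod_{i=1}^nF_i(\varepsilon/\lambda_i)>0,\qquad0<d<\frac{\varepsilon H_0}{2}.$$

**Step 1. Levels.** Consider the grid points $\varepsilon,\varepsilon+d,\varepsilon+2d,\dots$ that lie strictly below $\lambda_{n-1}$. Create a level for each pair $(\theta,i)$ in which $\theta$ is such a grid point and $\theta<\lambda_i$. Order the levels lexicographically, and write the $k$th as $(\theta_k,o(k))$.

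Bidders $n-1$ and $n$ have a level at every grid point, so consecutive levels have different owners and $o(K)=n$. Each bidder's first level has threshold $\varepsilon$.

The *band* of level $k$ consists of the owner's types from $\theta_k$ up to her next threshold, or up to $\lambda_{o(k)}$ if there is none. Let $\alpha_k<\beta_k$ be its endpoints in quantiles, and note that $\alpha_k>0$. Types below $\varepsilon$ form band $0$ and will abstain.

Bands $1,\dots,K-1$ have length at most $d<\varepsilon$. Hence, giving the object to the bidder in the highest band, and withholding it if all are in band $0$, yields an expected weighted value of at least $h(\lambda)-\varepsilon$.

For $0\le k\le K$, let $H_k$ be the probability that all bidders are in bands at most $k$. Let $G_{ik}$ be the corresponding probability for $i$'s opponents. For $k\ge1$, put

$$\omega_k=\frac{H_k-H_{k-1}}{H_{k-1}}>0,\qquad\Delta_{ik}=G_{ik}-G_{i,k-1}.$$

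Then $\Delta_{ik}=\omega_kG_{i,k-1}$ if $i\ne o(k)$, and $\Delta_{ik}=0$ if $i=o(k)$. Also, $\sum_k\omega_k\le1/H_0$.

**Step 2. Benchmark transfers.** For $i\ne o(k)$, let $p_{ik}$ be the threshold of $i$'s first level above $k$, or $\theta_k+d$ if there is none. Thus $p_{ik}\in\{\theta_k,\theta_k+d\}$. Let $\bar p_k$ be the average of these $n-1$ numbers. Starting from $R_0=C_{i0}=0$, define

$$R_k-R_{k-1}=\omega_k(\bar p_k-R_k),\qquad C_{ik}-C_{i,k-1}=\begin{cases}\omega_k(p_{ik}-R_k)&\text{if }i\ne o(k),\\0&\text{if }i=o(k).\end{cases}\tag{5}$$

The first equation gives

$$H_kR_k=\sum_{l=1}^k(H_l-H_{l-1})\bar p_l\le(H_k-H_0)(\theta_k+d).$$

Therefore

$$R_k\le\theta_k+d-\varepsilon H_0<\theta_k-d.\tag{6}$$

In particular, $C_{ik}>C_{i,k-1}$ whenever $i\ne o(k)$.

Set $c_k=C_{o(k),k}$, and set $r_{jk}=R_k-C_{jk}$ for $j\ne o(k)$. The charge $c_k$ strictly increases along each bidder's levels. Summing (5) over bidders gives $\sum_iC_{ik}=(n-1)R_k$, so

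$$\sum_{j\ne o(k)}r_{jk}=c_k.\tag{7}$$

For $0\le m\le K$, define

$$U_{im}(u)=G_{im}(u-C_{im})-\varepsilon G_{i0}-\sum_{l=1}^m\Delta_{il}r_{il},$$

where terms with $o(l)=i$ are omitted. For $i\ne o(m)$, (5) shows that

$$U_{im}(u)-U_{i,m-1}(u)=\Delta_{im}(u-R_m)-G_{i,m-1}(C_{im}-C_{i,m-1})=\Delta_{im}(u-p_{im}).$$

Consequently,

$$U_{im}(u)=G_{i0}(u-\varepsilon)+\sum_{l=1}^m\Delta_{il}(u-p_{il}).$$

Let $k^-$ be the previous level of $o(k)$, with $k^-=0$ if there is none. For $i=o(k)$, we obtain

$$U_{im}(\theta_k)\text{ is constant over }k^-\le m\le k,\text{ and it is zero if }k^-=0.\tag{8}$$

**Step 3. Bids.** We keep the receipts $r_{jk}$ and perturb the winner's total charge $\sum_js_{jk}$ to a number $\hat c_k$ near $c_k$. Let $L$ be the level of the highest bid among $i$'s opponents, with $L=0$ if they all abstain, and put $r_{i0}=\varepsilon$. The gain of type $u$ from bidding $b$ instead of abstaining is

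$$\pi_i(b,u)=\mathbf E\big[\mathbf 1\{i\text{ wins with }b\}\,(u-\lambda_ib-c-r_{iL})\big],\tag{9}$$

where $c$ is the total charge at the level of $b$.

Fix a small $\eta>0$. We divide band $k$ into three consecutive parts:

- a *lower fringe*, which bids in $(a_{k-1},a_k)$;
- a *pool*, which bids $a_k$;
- an *upper fringe*, which consists of the quantiles in $(\beta_k-\eta,\beta_k)$ and bids in $(a_k,a_{k+1})$.

Band $1$ has no lower fringe, and band $K$ has no upper fringe. The finitely many boundary types bid the pooling bid of their band.

We construct these objects by induction. As $\eta\to0$, all bids and fringe masses will be $O(\eta)$, and $\hat c_k\to c_k$. These properties and (9) imply that, for a bid $b\in(a_m,a_{m+1})$ carrying a charge $c$,

$$\pi_i(b,u)=U_{im}(u)+G_{im}(C_{im}-c)+o(1).\tag{10}$$

The error is uniform in $b$, $u$, and bounded $c$. The formula also applies to one-sided limits at the endpoints, and it uses only the opponents' bids up to the point in question.

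Start with $a_1=0$ and $\hat c_1=c_1=0$. Type $\theta_1=\varepsilon$ of $o(1)$ is then indifferent between bidding $0$ and abstaining.

Suppose that $k<K$ and that $\hat c_1,\dots,\hat c_k$ and all bids up to and including $a_k$ have been defined. Put $i=o(k)$ and $j=o(k+1)$. Bidder $j$'s *previous option* is the limit of bids approaching $a_{l+1}$ from below, where $l=(k+1)^-$, or abstention if $l=0$.

Choose $\hat c_{k+1}$ so that her type $\theta_{k+1}$ is indifferent between her previous option and the limit of bids approaching $a_k$ from above. This equation involves only bids already defined. It is affine in $\hat c_{k+1}$, with a coefficient of absolute value at least $H_0$. By (8) and (10), its solution converges to $C_{jk}=c_{k+1}$.

Next, solve the following system for $b(x)$ and $y(x)$ on $[\beta_k-\eta,\beta_k]$, starting from $b=a_k$ and $y=\alpha_{k+1}$:

$$\begin{aligned}\lambda_j\,x\,b'&=\varphi_j(y)-\lambda_jb-\hat c_{k+1}-r_{jk},\\ \big(\varphi_i(x)-\lambda_ib-\hat c_k-r_{i,k+1}\big)\,y'&=\lambda_i\,y\,b'.\end{aligned}\tag{11}$$

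As $\eta\to0$, the right side of the first equation tends, at the initial point, to $\theta_{k+1}-R_k>0$. The coefficient of $y'$ tends to

$$\varphi_i(\beta_k)-R_{k+1}+C_{i,k+1}-C_{ik}>\theta_k-R_{k+1}>0,$$

where the last inequality uses (6) and $\theta_{k+1}\le\theta_k+d$.

Thus, for small $\eta$, (11) expresses $b'$ and $y'$ as continuous, positive, uniformly bounded functions on a fixed neighborhood of the limiting initial point. By Peano's existence theorem, it has a solution on the whole interval. Both functions are strictly increasing and change by $O(\eta)$.

Let quantile $x$ of bidder $i$ and quantile $y(x)$ of bidder $j$ bid $b(x)$, and set $a_{k+1}=b(\beta_k)$. This completes the induction. Every pool has positive mass for small $\eta$.

**Step 4. Best responses.** Only $i=o(k)$ and $j=o(k+1)$ bid in $(a_k,a_{k+1})$. Let $Z>0$ be the probability that all remaining active bidders are in bands below $k$. Up to terms independent of $x$, (9) gives

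$$\begin{aligned}\pi_j(b(x),u)&=Z\,x\,\big(u-\lambda_jb(x)-\hat c_{k+1}-r_{jk}\big),\\ \pi_i(b(x),u)&=Z\,y(x)\,\big(u-\lambda_ib(x)-\hat c_k-r_{i,k+1}\big).\end{aligned}$$

By (11), the derivatives with respect to $x$ are, respectively,

$$Z\big(u-\varphi_j(y(x))\big)\qquad\text{and}\qquad Z\,y'(x)\big(u-\varphi_i(x)\big).\tag{12}$$

Now fix any active bidder $i$. Call a bid *regular* if it lies in $(a_{k-1},a_{k+1})$ for a level $k$ that she owns. For $k=1$ this interval is replaced by $[0,a_2)$, and for $k=K$ by $(a_{K-1},a_K]$.

Let type $u$ move from abstention upward through the regular bids. Her payoff is continuous at her own pooling bids, since no opponent has an atom there. Within a fringe, (12) shows that it changes with the sign of $u-u'$, where $u'$ is her type assigned to the current bid. When she enters level $k$, the indifference condition shows that it changes by $u-\theta_k$ times the increase in her winning probability. In this case put $u'=\theta_k$.

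The comparison type $u'$ is nondecreasing along the path. It is at most $u$ before her assigned action and at least $u$ after it. Hence, apart from boundary types, her assigned action is optimal among regular bids and abstention. It is also weakly better than any limit of regular bids.

Three kinds of bids remain.

*Bids in $[a_{k^-+1},a_{k-1}]$, where $k\ge2$ is one of her levels.* These carry the charge $\hat c_k$. Let $\bar U$ be the constant in (8), and define

$$B_m=\bar U-G_{im}(c_k-C_{im}),\qquad k^-\le m\le k-1.$$

Then $B_{k-1}=\bar U$, and $B_m<\bar U$ for $m<k-1$. By (10), type $\theta_k$ obtains $B_m+o(1)$ from such a bid in $(a_m,a_{m+1})$, where $m\le k-2$. From the bid $a_m$, which ties with an opponent's atom, she obtains $(B_{m-1}+B_m)/2+o(1)$.

For small $\eta$, all these payoffs are strictly below her common payoff $\bar U+o(1)$ from the previous option and from bids approaching $a_{k-1}$ from above. The winning probability of such a bid lies between the winning probabilities of these two options. Payoffs are affine in $u$, with slope equal to the winning probability. Thus types below $\theta_k$ prefer the first option to the bid, and types above $\theta_k$ prefer the second.

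*Bids of level $\infty$.* Set $r_{j\infty}=0$, and take $s_{j\infty}$ large enough that (9) is negative for all such bids.

*Bids above $a_K$ by bidder $n$.* She already wins with probability one at $a_K$, with the same charge.

The constructed strategies are therefore an equilibrium.

**Step 5. Properties (a)–(d).** Property (d) holds by construction. For (a), the bidder in the highest band wins except with probability $O(\eta)$, and bids are $O(\eta)$. By (7), weighted transfers after a sale sum to $-n\varepsilon+o(1)$. The weighted payoff is thus at least $h(\lambda)-(n+2)\varepsilon$ for small $\eta$.

It remains to split the charge $\hat c_k$. For $i=o(k)$ and $j\ne i$, let

$$s^0_{jk}=\sum_{l\le k:\ o(l)=j}\omega_l(p_{il}-R_l),\qquad s_{jk}=(1-\varepsilon)s^0_{jk}+\frac{\hat c_k-(1-\varepsilon)c_k}{n-1}.$$

By (5), $\sum_js^0_{jk}=c_k$, so $\sum_js_{jk}=\hat c_k$. Along $i$'s levels, $s^0_{jk}$ is nondecreasing. The second term of $s_{jk}$ converges to $\varepsilon c_k/(n-1)$, which is nonnegative and strictly increasing. This proves (c) for small $\eta$ and large $s_{j\infty}$.

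Finally, (5) gives

$$r_{jk}=\sum_{l\le k:\ o(l)=j}\omega_l(\bar p_l-R_l)+\sum_{l\le k:\ o(l)\ne j}\omega_l(\bar p_l-p_{jl}).$$

Hence $|r_{jk}-s^0_{jk}|\le d\sum_l\omega_l<\varepsilon/2$. Since $r_{jk}\le R_k<1$, we have $s^0_{jk}<2$. It follows that $s_{jk}\ge r_{jk}-3\varepsilon$ for small $\eta$, which proves (b). ∎

### A.4 Proof of Proposition 2

We first dispose of the vectors with fewer than two positive coordinates. In each of the next three cases, $\ell=1$, unspecified transfers are zero, $\lambda\cdot X\le0$, and $\lambda\cdot z=h(\lambda)$. Inequality (2) then follows from (1).

**Case 1. Exactly one coordinate $\lambda_i$ is positive.** Bidder $i$ bids $0$ and the others abstain. If some $j\ne i$ wins, $j$ is fined $1$ and $i$ is fined $1/\lambda_i$.

**Case 2. No coordinate is positive and at least two are negative.** All bidders abstain. If $j$ wins, she is fined $1$, and some $i\ne j$ with $\lambda_i<0$ is credited $1/|\lambda_i|$.

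In both cases the fine removes any gain from an unprescribed win, and the offsetting transfer arises only when another bidder deviates.

**Case 3. $\lambda_i=-1$ for some $i$.** A bidder $j\ne i$ bids $1$ and is fined $2$ unless she wins. Bidder $i$ bids $F_i(v_i)$, which is uniform on $[0,1]$, and the others abstain. A bid $b\in[0,1]$ gives $j$ the payoff $b(v_j+2-b)-2$, which is increasing in $b$. Higher bids and abstention are worse than bidding $1$. Nobody else can win for less than $1$.

**Case 4. At least two coordinates are positive.** Use the round of Section 5, with a ladder auction for $\gamma=\rho/(2N^2+2)$. Its length satisfies

$$\ell-T=n(n-1)(\log_2T+K+2).$$

Let $\sigma>0$ be the smallest of the increments in Proposition 1(c). Choose $T$ so large that

$$T\sigma\ge2\qquad\text{and}\qquad T\rho/2\ge3(\ell-T)+2.\tag{13}$$

Restrict $\delta$ so that $\delta^T\ge1/2$ and $\sum_{t<T}\delta^t\ge T-1$. We will choose $P$ and then $D$, independently of $\delta$.

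**Lemma 1.** *There is a $\mu>0$, depending only on the ladder auction and its equilibrium, such that the following statements hold in any audit that is not void.*

*(a) Suppose that the claimant has not yet claimed, that she owns level $k<K$, and that her audited bid was at least $a_{k+1}$. She assigns probability at least $\mu$ to $o(k+1)$ having bid $a_{k+1}$ at the audited date.*

*(b) In the challenge and trial periods, a justified witness is certain that the claimant is guilty, and an unjustified witness is certain that she is not.*

*(c) In the trial, a guilty claimant is certain that the witness is justified, and a claimant who is not guilty is certain that he is not.*

*Proof.* Fix the public history, and group each date of the bidding stage with its audit, if it has one. Prescribed actions in a group depend on private information only from that group. Values, trembles, and tie-breaks are independent across periods. Thus, for each $\kappa$, a bidder's posterior factors across groups, and only her observations within the group of the audited date $\tau$ matter.

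For (a), consider the event that, at $\tau$, bidder $o(k+1)$ bids $a_{k+1}$, all other opponents abstain, and the claimant wins. By Proposition 1(d), its probability has a positive lower bound $\mu$, uniformly over $k$ and over her bids of at least $a_{k+1}$. Conditioning on her win only raises this probability. The audit has so far revealed nothing to her, because her opponents were prescribed to abstain.

The claimant won at $\tau$, so a justified witness implies a guilty claimant. This proves the first statement of (b) and the second statement of (c).

Consider an unjustified witness after a claim $k$. By Proposition 1(d), there is positive probability that, at $\tau$, the claimant bid in $(a_k,a_{k+1})$ and above any bid of his, while all others abstained. In that event she is prescribed to claim $k$.

If the witness made no positive bid in the period of the claim, this event explains his observations without trembles. If he made a positive bid and lost, one tremble by the claimant in that period is necessary, and this event explains his observations with probability of order $\kappa$. In either case, a claim made against a prescribed abstention has probability $O(\kappa^2)$ and vanishes from the limit belief. He is therefore certain that her claim was prescribed, which means that she is not guilty.

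For a guilty claimant in the trial, use the event from (a). In that event the witness is prescribed to challenge. It explains her observations without trembles or, if she lost the challenge period with a positive bid, with one tremble of order $\kappa$. A challenge made against a prescribed abstention has probability $O(\kappa^2)$. She is therefore certain that the witness is justified. ∎

We now check one-period deviations, working backward. Behavior in one audit does not affect prescribed play or transfers in another. When a bidder expects all others to abstain, a positive bid is worse than a bid of $0$.

**Step 1. Trial.** Let $P\ge2$. By Lemma 1, a party who is prescribed to bid is certain that the other abstains. Bidding $0$ gives at least $-P$, while abstaining gives $-2P$. A party who is prescribed to abstain is certain that the other bids. Abstaining gives $0$, while winning gives at most $1-P<0$.

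**Step 2. Challenge.** A justified witness who challenges receives the object for free and pays nothing in the trial, so challenging is optimal. An unjustified witness who challenges expects to win the trial as well and to be fined. His gain is at most $2-P\le0$.

**Step 3. Claim.** Suppose that the claimant is entitled at level $k$, and let $b$ be her audited bid. Write

$$S_l=\frac{T\delta^\tau}{\lambda_i}\sum_{j\in J}s_{jl}$$

for her stake after a claim $l$. The object she receives by claiming, net of the charge $\delta^t\mathbf E[v_i]$, is worth between $-1$ and $1$. For a future claim, it is worth zero in expectation.

If $b<a_{k+1}$, neither this claim nor a later one is challenged. Claiming now gives at least $-1-S_k$. Waiting gives $-S_l$, where $l$ is her next level or $\infty$. By (13), $S_l-S_k\ge T\sigma/2\ge1$, so claiming now is optimal.

If $b\ge a_{k+1}$, waiting leads to an unchallenged claim and gives at least $-S_\infty$. By Lemma 1(a), claiming now gives at most $1-S_k-\mu(P-1)$. Choose $P$ so that $\mu(P-1)\ge1+S_\infty-S_k$ for all $i$, $J$, $k$, $\tau$, and $\delta$. Waiting is then optimal.

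**Step 4. Selection.** Suppose that everyone follows the strategies in the audit stage. Whatever the earlier bids were, each claim equals the level of the audited bid and no challenge occurs. A bidder's expected payoff from the audit stage is then a sum of stakes, one for each pair $(i,j)$.

The term for $(i,j)$ depends on the selected dates only through $\tau_{ij}$, and it is zero for every bidder outside $\{i,j\}$. The bidder who selects $\tau_{ij}$ thus cares only about her current value net of the median charge, and her prescribed rule is optimal. Under prescribed play, each $\tau_{ij}$ is uniform and independent of the bidding stage. The same is true when the coin is used.

**Step 5. Bidding.** Each pair selects date $t$ with probability $1/T$, and its stakes are multiplied by $T\delta^t$. The part of an active bidder's expected payoff that depends on her action at $t$ is therefore $\delta^t$ times her payoff in the ladder auction. By Proposition 1, her prescribed action is optimal for almost every value.

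**Step 6. Trespass.** Represent tie-breaking by a random priority order. A bid by someone who is not entitled either leaves the announcement unchanged or makes her a trespasser. In the first case, it affects neither payoffs nor later prescribed play. All payoffs under prescribed play and all transfers other than trespass fines are bounded, so a sufficiently large $D$ makes the second case unprofitable.

Under the strategies, no opponent trespasses after any history. The fine imposed for another bidder's trespass therefore does not affect Steps 1–5, and the profile is a sequential equilibrium of the round.

**Step 7. Inequality (2).** The fees of the bidding stage and the trial fines lower $\lambda\cdot X$. The two fines for a trespass by $m$ contribute $-\lambda_mD-D\le0$. The stakes of each pair contribute at most $T\gamma$, by Proposition 1(b). The remaining charges contribute at most one per period after the bidding stage. Hence, at every public history,

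$$\lambda\cdot X\le N^2T\gamma+(\ell-T).$$

By Proposition 1(a) and Steps 4 and 5,

$$\lambda\cdot z\ge\sum_{t<T}\delta^t\big(h(\lambda)-\gamma\big)-(\ell-T)\ge T\big(h(\lambda)-\gamma\big)-1-(\ell-T).$$

Since $h(\lambda)\le1$, (1) gives $\ell\,\lambda\cdot w\le T(h(\lambda)-\rho)+(\ell-T)$. Combining these bounds with (13),

$$\lambda\cdot(\ell w+X-z)\le-\frac{T\rho}{2}+3(\ell-T)+1\le-1.$$

Bids and transfers are bounded uniformly in $\delta$, so $\lambda$ is enforceable. ∎
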